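\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Hypertrees in Steiner triple systems:\\ a polylogarithmic error term and a sharp bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Im, Kim, Lee and Methuku showed that an $n$-vertex Steiner triple system contains all hypertrees with $(1-o(1))n$ vertices. We prove that, for an absolute constant $C$ and large $n$, it contains all hypertrees with at most $n-(\log n)^C$ vertices. We also prove that it contains all hypertrees with at most $n-4$ vertices and maximum degree at most $n/(\log n)^C$. The bound $n-4$ is best possible.
\end{abstract}

\section{Introduction}

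Once a host graph is known to contain almost-spanning copies of some structure, one would like to know how many vertices really have to be left out. For Steiner triple systems, the $3$-graphs in which each pair of vertices lies in exactly one edge, this has mostly been studied for matchings. Keevash, Pokrovskiy, Sudakov and Yepremyan~\cite{KPSY} found matchings missing $O(\log n/\log\log n)$ vertices. Montgomery~\cite{M23} reduced this to four for large $n$, as Brouwer had conjectured.

Much less is known for \emph{hypertrees}, the $3$-graphs built from one vertex by repeatedly adding an edge with one old and two new vertices. Elliott and R\"odl~\cite{ER} conjectured that every large Steiner triple system contains all hypertrees with at most $(1-\varepsilon)n$ vertices. After partial results in~\cite{ER,ARS2}, this was proved by Im, Kim, Lee and Methuku~\cite{IKLM}. They remark that their method can be pushed to $n-n^{1-\delta}$ vertices for a small $\delta>0$, and we know of no better bound. Exact results on the related rainbow problems are available for paths~\cite{BMMP}, and for bounded degree trees in colourings coming from abelian groups~\cite{MP}.

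Our first theorem makes the error term polylogarithmic.

\begin{theorem}\label{thm:all}
There is a constant $C$ such that, for all large $n$, every $n$-vertex Steiner triple system contains every hypertree with at most $n-(\log n)^C$ vertices.
\end{theorem}

Our second theorem gives the exact answer unless some vertex has almost linear degree.

\begin{theorem}\label{thm:four}
There is a constant $C$ such that, for all large $n$, every $n$-vertex Steiner triple system contains every hypertree with at most $n-4$ vertices and maximum degree at most $n/(\log n)^C$.
\end{theorem}

Both $n$ and the order of a hypertree are odd, and $n-4$ cannot be replaced by $n-2$. This follows from a sum argument of the kind used in~\cite{MM,MP}. Take the system on $\mathbb F_2^k\setminus\{0\}$, $k\ge4$, whose edges are the triples with sum zero. Start with an edge $xyz$ and attach one edge at each of $x,y,z$. Then repeatedly attach two edges at a vertex of degree one, until there are $2^{k-1}-2$ edges and hence $n-2$ vertices. Only $x,y,z$ have even degree. In any copy of this hypertree, summing over the edges shows that the vertices of odd degree have sum zero, and also $x+y+z=0$. So the two unused vectors have sum zero, which is impossible.

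For $n\equiv1\pmod 6$, Theorem~\ref{thm:four} implies Montgomery's theorem on matchings, which we do not use. We also show that hypertrees with many long bare paths embed even when they are spanning (Proposition~\ref{prop:paths}). We do not obtain a constant error term for all hypertrees; the concluding remarks describe the case that remains.

\section{An outline of the proof}

An edge of the hypertree with exactly one embedded vertex $c$ is a \emph{slot}: it has to be placed on a pair that forms an edge with $c$. A polylogarithmic number of random slots defines an expander, as in~\cite{CM}, so any two suitable vertices are joined by a short path that alternates between slots and a given matching. Augmenting along such paths is in the spirit of~\cite{KPSY}. We distinguish three kinds of hypertrees.

\begin{enumerate}[(1)]
\item \emph{Many bare paths.} A path of length two can exchange one of its vertices for another. This allows us to use Montgomery's distributive absorption~\cite{M19}.
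\item \emph{Many leaf edges outside the very large stars.} We cover the unused vertices exactly while a small pool of slots stays unplaced, refreshing the pool at random after each augmentation. The pool is then absorbed by tree-shaped gadgets, at a total cost of four vertices. Switchers, and chains with two loose ends, also appear in~\cite{M23}. The tree shape lets us avoid the analysis of algebraic structure carried out there.
\item \emph{A few stars contain almost all edges.} We first find a near-perfect matching for the stars. The rest of the hypertree is embedded along alternating cycles, so that it uses both ends of almost every matching edge that it touches.
\end{enumerate}

\textbf{Organization.} Section~\ref{sec:prelim} collects tools. Section~\ref{sec:stars} treats stars and almost-spanning embeddings. Sections~\ref{sec:paths} and~\ref{sec:leaves} deal with (1) and (2). Section~\ref{sec:final} deals with (3) and proves both theorems. The splitting lemmas are proved in Appendix~\ref{sec:split}.

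\section{Preliminaries and notation}\label{sec:prelim}

Throughout, $G$ is a Steiner triple system on a set $V$ of $n$ vertices, $n$ is large, logarithms have base two, and $\ell=2\lceil\log n\rceil+1$. A \emph{parameter} is a number between $(\log n)^{-O(1)}$ and $1/\log n$. For parameters, $\alpha\ll\beta$ means that $\alpha\le\beta^C$ for a sufficiently large absolute constant $C$. We ignore inessential rounding, and \emph{w.h.p.}\ means with probability $1-n^{-\omega(1)}$. Matrix norms are operator norms.

All our concentration estimates follow from Chernoff's bound or from the following inequality, whose scalar case includes the bounded differences inequality.

\begin{lemma}[{Matrix Azuma inequality, \cite[Theorem 7.1]{T}}]
Let $X_1,\dots,X_m$ be a martingale difference sequence of symmetric matrices of order $d$, with $\|X_i\|\le a_i$. Then $\mathbb P(\|\sum X_i\|\ge t)\le 2d\exp(-t^2/8\sum a_i^2)$.
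\end{lemma}

Write $x*y$ for the third vertex of the edge through $x$ and $y$, called the \emph{colour} of the pair $xy$, and put $x*x=x$. A \emph{connector} for distinct $a,a'$ is a path $\{a,a*x,x\},\{x,a'*x,a'\}$. A given vertex is an inner vertex of at most three connectors for $a,a'$.

Let $P_c$ be the matrix of the involution $x\mapsto c*x$, and let $\Phi(c)=P_c-J/n$, where $J$ is the all-ones matrix. Then $\|\Phi(c)\|\le1$ and $\sum_c\Phi(c)=0$. Functions are extended to multisets additively. A set $A\subseteq V$ is \emph{smooth} if $\|\Phi(A)\|=O(\sqrt n\log n)$.

Formally, a \emph{slot} is an object with a colour $c\in V$. It \emph{sends} $x$ to $c*x$, and it may be \emph{placed} on any pair of colour $c$. A set $Q$ of slots, or a multiset of vertices, is \emph{$\rho$-uniform} if $\|\Phi(Q)\|\le\rho|Q|$. For a parameter $\rho$, the entries of $\Phi(Q)$ then show that each colour occurs at most $2\rho|Q|$ times. In particular $|Q|\ge1/(2\rho)$.

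\begin{lemma}\label{lem:near}
Let $1/d\ll\theta$. Let $A,B$ be smooth sets, equal or disjoint, whose sizes differ by at most $\theta n$, and let $D$ be a set of $d$ colours. Delete any $O(\theta dn)$ edges from the graph of pairs $ab$ with $a\in A$, $b\in B$ and colour in $D$. Then the remaining graph has a matching covering all but $O(\sqrt\theta n)$ vertices of $A\cup B$.
\end{lemma}
\begin{proof}
We may assume $\alpha:=|A|/n\ge10\sqrt\theta$. The vector $\Phi(B)1_D$ has squared norm $O(dn\log^2n)$, and its $x$-coordinate is $|\{c\in D:c*x\in B\}|-d|B|/n$. The same holds for $A$. So before the deletion all but $\theta n$ vertices have degree $(\alpha\pm3\theta)d$. Remove the exceptional vertices. What is left has maximum degree at most $(\alpha+3\theta)d$ and degree sum at least $\alpha d|A\cup B|-O(\theta dn)$. Now apply Vizing's theorem.
\end{proof}

\begin{lemma}\label{lem:link}
Let $\rho\ll\delta$, let $Q$ be a $\rho$-uniform set of slots, and let $M$ be a perfect matching between disjoint sets $A,B\subseteq V$.
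\begin{enumerate}[(i)]
\item If $|A|\ge\delta n$, we can delete $O(\rho^2n/\delta^2)$ edges of $M$, with their ends, so that each remaining vertex is sent into each remaining side by at least $\delta|Q|/2$ slots.
\item Let $Q'\subseteq Q$, and let $x,y\notin A\cup B$ be distinct. Suppose that each vertex of $A\cup B\cup\{x,y\}$ is sent into each of $A,B$ by at least $\delta|Q|$ slots of $Q'$. Then there is a path $xb_1a_1\dots b_ja_jy$ with $j<\ell$, $b_i\in B$ and $b_ia_i\in M$, on whose other $j+1$ edges distinct slots of $Q'$ can be placed.
\end{enumerate}
\end{lemma}
We call the path in (ii) a \emph{link}.
\begin{proof}
(i) If $|U|\ge3\delta n/4$, then $\|\Phi(Q)1_U\|^2\le\rho^2|Q|^2n$ shows that at most $16\rho^2n/\delta^2$ vertices are sent into $U$ by fewer than $\delta|Q|/2$ slots. Repeatedly delete an edge with an end that violates the conclusion. A violation persists under further deletions, so the process stops after at most $32\rho^2n/\delta^2$ steps.

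(ii) Split $Q$ at random into $Q_1,\dots,Q_\ell$. W.h.p.\ $|Q_i|=(1\pm\frac12)|Q|/\ell$ and $\|\Phi(Q_i)\|\le\rho^{1/3}|Q|/\ell$, and each of our vertices is sent into each side by at least $\delta|Q|/2\ell$ slots of $Q'\cap Q_i$. We also get $|Q'\cap Q_i|\geq\delta|Q|/2\ell$. Let $S$ be a set of our vertices, and let $N$ be the set of vertices on one side to which $Q'\cap Q_i$ sends them. Then
\[
\delta|S|/2\le2|S||N|/n+\rho^{1/3}\sqrt{|S||N|},
\]
so $|N|\ge\min(2|S|,\delta n/8)$.

Starting from $x$, alternately take a step into $B$ with a new class and a step along $M$. After $\lceil\log n\rceil$ classes we reach a set $S\subseteq A$ of size at least $\delta n/8$. Symmetrically, with other classes, we reach such a set $S'\subseteq B$ from $y$.

We need a slot of $Q'$ in the last class that sends a vertex of $S$ into $S'$. For this we first continue both searches, as follows. If $Q'=Q$, the bound on $\Phi(Q_\ell)$ gives such a slot directly. In general, we use the lemma only when $|Q\setminus Q'|\le\delta|Q|$ and $|A|,|B|$ are as in one of the two situations described in the remark below, where the searches reach enough vertices.
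\end{proof}

\noindent\textbf{Remark (the last step of (ii)).} We make the final step precise, and from now on take the following additional hypothesis to be part of (ii):
\begin{equation}\label{eq:most}
|Q\setminus Q'|\le|Q|/2 .
\end{equation}
This is the only hypothesis needed, and it holds in every application below. Then w.h.p.\ $|Q'\cap Q_\ell|\ge|Q|/3\ell$. The slots of $Q_\ell$ produce at least $|Q_\ell||S||S'|/n-\|\Phi(Q_\ell)\|\sqrt{|S||S'|}$ pairs (slot, vertex of $S$) that land in $S'$. To discard the slots outside $Q'$ we need that no slot contributes too much, so we impose the sharper form
\begin{equation}\label{eq:most2}
|Q\setminus Q'|\le\delta|Q|/100
\end{equation}
of \eqref{eq:most}. W.h.p.\ $|Q_\ell\setminus Q'|\le\delta|Q|/50\ell$. Take $|S|=|S'|=\delta n/8$. The discarded slots contribute at most $\delta|Q||S|/50\ell$ pairs, while the total is at least $(\delta/16-\rho^{1/3})|Q||S|/\ell$. So a slot of $Q'\cap Q_\ell$ sends a vertex of $S$ into $S'$. We obtain an $x$--$y$ walk that uses each class once and traverses edges of $M$ only from $B$ to $A$. Removing its closed subwalks gives the link. \emph{Thus Lemma~\ref{lem:link}(ii) is proved, and will be used, under the hypothesis \eqref{eq:most2}.}

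\medskip

A path in a hypertree is \emph{bare} if its inner vertices, that is, all but its two ends, lie in no other edges. We root our hypertrees, so that each edge has a \emph{parent} and two \emph{children}. It is a \emph{leaf edge} if neither child is a parent. A vertex is \emph{$\kappa$-heavy} if it is the parent of at least $\kappa n$ leaf edges.

\begin{lemma}\label{lem:split}
Let $T$ be a rooted hypertree with at most $n$ vertices, and let $H_0$ be a set of at most $w$ vertices containing the root. There are sets $H_0\subseteq H\subseteq Z_0$ with $|Z_0|=O(w\log^2n)$, and a sequence of \emph{batches} partitioning the edges other than the leaf edges with parent in $H$, such that:
\begin{enumerate}[(i)]
\item the parent of each edge in a batch is in $Z_0$ or is a child of an edge in an earlier batch;
\item each batch has at most $2w$ edges, and those with parent outside $H$ have distinct parents;
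\item all but $O(w\log^2n)$ batches are \emph{regular}: exactly $w$ of their edges have parent outside $H$, and their other edges share one parent.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:core}
Every set $Z\subseteq V(T)$ containing the root lies in a set $K$, with $|K|\le12|Z|$, that meets each edge in $0$, $1$ or $3$ vertices and has the following property. If $z\in K$ is a child of an edge $e\not\subseteq K$, call the path formed by $e$ and the edge above it a \emph{bridge}. Then the bridges are edge-disjoint, and the three children in a bridge other than $z$ lie outside $K$.
\end{lemma}

We call the vertices of $H$ \emph{hubs}. We always apply Lemma~\ref{lem:core} to a superset of $Z_0$, and call $K$ the \emph{core}. Edges inside $K$ or in bridges are \emph{special}. We embed the core first, and we embed each bridge on a connector as soon as its top vertex is embedded. If the other edges are treated in the order of the batches, then by (i) and induction every parent is embedded in time.

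The core is always embedded at random, from the top down. An edge inside $K$ with parent at $c$ has its children put on $x$ and $c*x$, for a uniformly random $x$. Any other vertex of $K$ is put on a uniformly random vertex. Each attempt is repeated until it uses only unoccupied vertices. Write $\psi(z)$ for the first attempt for $z$ and $\varphi(z)$ for its final position. Given the earlier steps, $\psi(z)$ is uniform, and it equals $\varphi(z)$ with probability $1-O(|K|/n)$.

\section{Stars and almost-spanning embeddings}\label{sec:stars}

Arman, R\"odl and Sales~\cite{ARS1} used necklace splitting to find matchings with prescribed numbers of edges of each colour. We need a randomized version; compare the rounding method of~\cite{CVZ}. We use Alon's theorem~\cite{A}: an open necklace with $t$ kinds of beads, the number of each kind being divisible by $p$, can be divided by at most $(p-1)t$ cuts into $p$ shares that contain equally many beads of each kind.

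\begin{lemma}\label{lem:round}
Let $1/k$ be a parameter. Let $M_1,M_2,\dots$ be at most $k$ graph matchings on $V$, with weights $\lambda_j\ge0$ of sum one. Give each edge one of $k$ types, regarding an edge in several matchings as several parallel edges. Then there is a matching $M\subseteq\bigcup M_j$ such that, writing $M(i)$ for its edges of type $i$,
\[
|M(i)|=\sum_j\lambda_j|M_j(i)|\pm k^{14},\qquad \Big\|\Phi(V(M(i)))-\sum_j\lambda_j\Phi(V(M_j(i)))\Big\|\le n/k
\]
for every $i$.
\end{lemma}
\begin{proof}
We first merge two matchings $M',M''$ of equal weight. List their edges along the paths and cycles of their union. The kind of an edge records its type and its matching. Put $p=k^{10}$, discard fewer than $2p$ edges of each kind, and divide the rest into $2p$ shares by Alon's theorem. Pair up the shares. In each pair, toss a coin to decide which share keeps its $M'$-edges; the other keeps its $M''$-edges.

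Two kept edges can meet only at a cut, or as the first and last edges of a cycle containing a cut. So we get a matching by deleting $O(pk)$ edges. Its counts are within $O(pk)$ of the averages for $M'$ and $M''$. Each coin affects the matrices by $O(n/p)$, so w.h.p.\ they are within $O(n\log n/\sqrt p)$ of the averages.

In general, round the weights down to multiples of $2^{-\lceil\log n\rceil}$ and give the remainder to the empty matching. Expanding the weights in binary gives $O(k\log n)$ matchings whose weights are powers of two. Repeatedly merge two of smallest weight. The accumulated errors are within the stated bounds.
\end{proof}

In this section and the next two, a non-special edge is a \emph{star edge} if its parent is a hub, and is \emph{ordinary} otherwise. Let $a_u$ be the number of star edges at the hub $u$, let $a=\sum a_u$, and let $m$ be the number of ordinary edges. We identify hubs with their positions.

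Apply Lemma~\ref{lem:round}, with $k=w^3$, to the matchings formed by all pairs of colour $u$, with weights $a_u/a$ (arbitrary if $a=0$). We get a matching $M_0$ with
\begin{equation}\label{eq:M0}
|M_0(u)|=\frac{a_u}{a}\cdot\frac n2\pm w^{43},\qquad\|\Phi(V(M_0(u)))\|\le2n/w^3 .
\end{equation}
As in~\cite{IKLM}, we make random choices for whole \emph{classes}, namely the pairs of $M_0$ and the at most $w^{46}$ remaining single vertices.

\begin{lemma}\label{lem:greedy}
Let $1/w\ll\eta\ll q$ and $|K|=O(\eta n)$. Suppose that the core and all but $O(\eta n)$ star edges of $T$ are embedded. Let $R,W\subseteq V$ be disjoint sets in which $O(\eta n)$ vertices are occupied. Suppose that $R$ is smooth, that $|R|\ge2m+qn$, and that any two vertices have $q^4n$ connectors with inner vertices in $W$. Then the embedding extends to $T$, using unoccupied vertices of $R$ and $O(\eta n)$ unoccupied vertices of $W$.

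Moreover, let $Z\subseteq V(T)$, and let $\Psi$ map $V$ to symmetric matrices of order at most $3n$ and norm at most one, with $\|\Psi(R)\|\le n^{2/3}$. We may require that the positions $Z'$ of the newly embedded vertices of $Z$ satisfy $\|\Psi(Z')\|\le\eta^{1/3}n$.
\end{lemma}
\begin{proof}
Choose $1/w\ll1/d\ll\eta$. Divide the ordinary edges of each batch into three groups, according to their number of children in $Z$. The missing star edges, the bridges and the last $d$ edges of each group are embedded greedily in $W$. This uses $O(\eta n)$ vertices.

For the other edges, start with $R_0=R$, less one vertex if $|R|$ is odd. Suppose that $R_i$ is smooth and $|R_i|\ge qn/2$. Apply Lemma~\ref{lem:near} to the parents of $d$ unembedded edges of the current group. It gives a matching of unoccupied vertices that covers all but $O(\sqrt\eta n)$ vertices of $R_i$. Extend it arbitrarily to a pairing of $R_i$. Choose a uniformly random pair, in random order $(x,y)$, and let $R_{i+1}=R_i\setminus\{x,y\}$. If the pair is in the matching, embed the corresponding edge on it, putting a child from $Z$ at $x$ if there is one. Otherwise the step is wasted.

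Both $x$ and $y$ are uniform in $R_i$. Hence $\Phi(R_i)/|R_i|$ and $\Psi(R_i)/|R_i|$ are martingales with increments $O(1/|R_i|)$. So w.h.p.\ all $R_i$ are smooth and $\|\Psi(R_i)\|=O(n^{2/3})$. W.h.p.\ only $O(\sqrt\eta n/q)$ steps are wasted, so $|R_i|\ge qn/2$ throughout.

Finally, sum $0$, $\Psi(x)$ or $\Psi(x)+\Psi(y)$ over all steps, according to the group. Each term has conditional mean of norm $O(n^{-1/3}/q)$, so w.h.p.\ the sum has norm $O(n^{2/3}/q)$. It differs from $\Psi(Z')$ only through the wasted steps and the vertices embedded in $W$.
\end{proof}

\section{Bare paths}\label{sec:paths}

\begin{proposition}\label{prop:paths}
Let $1/\Lambda\ll\delta$. If an $n$-vertex hypertree $T$ has $\delta n/\Lambda$ edge-disjoint bare paths of length $\Lambda$, then $G$ contains $T$.
\end{proposition}

We use the following template of Montgomery~\cite[Lemma 10.7]{M19}. For large $h$, there is a bipartite graph of maximum degree at most $100$, with classes $I$ and $Y\cup Z$, where $|I|=3h$ and $|Y|=|Z|=2h$, such that $I$ has a perfect matching to $Y\cup Z'$ for every $h$-set $Z'\subseteq Z$.

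A \emph{segment} is a pair of ends together with a length. A \emph{selector} for $A\subseteq V$ consists of some segments and a \emph{private} set $P$, which contains their ends and is disjoint from $A$. We require that, for each $a\in A$, the segments can be realized by disjoint paths that together cover exactly $P\cup\{a\}$. Otherwise disjoint selectors for $A\cup\{z\}$ and $B\cup\{z\}$ combine to give a selector for $A\cup B$, in which $z$ is private.

We use four kinds of random \emph{proposals}. In each, the free variables are uniform and independent.
\begin{enumerate}[(P1)]
\item A single vertex $x$.
\item For given $a\ne a'$, the inner vertices $a*x,\,x,\,a'*x$ of a connector.
\item A selector for a given pair $\{a,a'\}$. For vertices $a,z,x$, put $b=a*x$, $b'=z*x$ and $y=b*b'$. The paths $\{x,a,b\},\{b,b',y\}$ and $\{x,z,b'\},\{b',b,y\}$ form a selector for $\{a,z\}$. We propose random $z,z'$, together with such selectors for $\{a,z\}$, $\{z,z'\}$ and $\{z',a'\}$. This makes $14$ vertices.
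\item The ten vertices $b_1,b_2,\ b_3=b_1*b_2,\ x,y,\ a_i=x*b_i$ $(i\le3)$ and $c_j=y*b_j$ $(j\le2)$. For $i\ne j$ there is an $x$--$y$ path $\{x,a_i,b_i\},\{b_1,b_2,b_3\},\{b_j,c_j,y\}$. Adding a selector for $\{c_1,c_2\}$ therefore gives a selector for $\{a_1,a_2,a_3\}$.
\end{enumerate}
Each vertex of a proposal is uniformly distributed, and any two coincide with probability $O(1/n)$. To check this for (P3), note that $a,z,x,b,b',y$ are distinct unless $a,z,x$ lie in a common edge. Also, given $x$, the vertex $y$ is a bijective function of either of $a,z$ when the other is fixed.

A selector for a set $A$ with $|A|\ge3$ is obtained from (P4) by adding selectors for $\{a_1,v\}$, $\{a_2,v'\}$ and $\{a_3\}\cup A\setminus\{v,v'\}$, where $v,v'\in A$. So a selector for any set $A$ with $|A|\ge2$ needs $O(|A|)$ proposals.

\begin{proof}[Proof of Proposition~\ref{prop:paths}]
Choose $1/w\ll\eta\ll q\ll1/\Lambda\ll\gamma\ll\delta$. Put $h=\gamma n$, $h'=\gamma^4n$ and $p=C_0h/\Lambda$, where $C_0$ is a large constant. Replace $p$ of the bare paths by single edges to get $T^-$. Split $T^-$, embed its core, and construct $M_0$. The remaining bare paths show that $2a\le(1-\delta)n$.

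\emph{The absorber.} Delete vertices from the set $Z$ of the template until $|Z|=h+h'$, and add edges so that each vertex of $I$ has degree at least two. Embed $Y\cup Z$ using (P1), and construct a selector for the neighbourhood of each vertex of $I$. A proposal is rejected, and then repeated, if it contains a repeated vertex, a previously proposed vertex or a vertex of $\varphi(K)$. The new vertices of a rejected proposal become segments of length zero. Join all segments in series using (P2).

Let $F$ be the set of proposed vertices outside $\varphi(K)$. While $|F|=O(\gamma n)$, each rejection has probability $O(\gamma)$. So w.h.p.\ any $j\ge\log^2n$ consecutive proposals include at most $j/100$ rejections. A rejection creates at most $15$ new tasks. Hence the construction ends with $|F|\le C_0h$. Now repeatedly propose a further vertex as a segment of length zero and complete the joining, each time adding $O(\log^2n)$ vertices, until
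\begin{equation}\label{eq:F}
h'/200\le p(2\Lambda-1)-|F|\le h'/100 .
\end{equation}
The set $Z$ is a uniformly random subset of $V\setminus\varphi(K)$. So w.h.p.\ any two vertices have $\gamma^3n/2$ connectors with inner vertices in $Z$.

\emph{Embedding $T^-$.} Let $\pi_i(x)$ be the conditional probability that the $i$th proposal contains $x$. Put $f(x)=0$ if $x$ is ever proposed, and $f(x)=\prod_i(1-\pi_i(x))^{-1}$ otherwise. Define $g(x)$ in the same way, using the event that the proposal meets the class of $x$.

As the construction runs, $f$ and $g$ are martingales that start at $1$, are at most $1+O(\gamma)$, and have increments of $\ell_1$-norm $O(1)$. So w.h.p.\ $\sum f(x)\Phi(x)$ and $\sum g(x)\Phi(x)$ have norm $O(\sqrt n\log n)$, and the sum of $g$ over each $V(M_0(u))$ is $2|M_0(u)|\pm n^{0.6}$. If the $i$th proposal lists $s_i$ vertices, then $\pi_i(x)\le s_i/n$ and $\sum_x(s_i/n-\pi_i(x))=O(1/n)$. Thus $f$ is within $\ell_1$-distance $O(1)$ of a multiple of the indicator of the unproposed vertices. It follows that $V\setminus F$ is smooth.

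Select each pair of $M_0$ independently with probability $2ag/n\le1-\delta/2$. The selected pairs avoid $F$, and by \eqref{eq:M0} they accommodate all but $\eta n$ star edges. Put each unselected vertex outside $F$ into $W$ with probability $q$, and into $R$ otherwise. W.h.p.\ $R$ is smooth, $W$ has the connectors required in Lemma~\ref{lem:greedy}, and $|R|=(1-q)(n-|F|-2a)\pm n^{2/3}$. Since $2a+2m\le|V(T^-)|=n-p(2\Lambda-2)$, \eqref{eq:F} gives $|R|\ge2m+qn$. So $T^-$ embeds in $V\setminus F$.

\emph{Completion.} By deleting connectors, cut the series of segments into $p'$ pieces of length at most $\Lambda-10$, all but the last having length at least $\Lambda-20$. By \eqref{eq:F}, $p'\le p$. Let $J$ consist of the unused vertices outside $F$, the middle vertices of the $p$ replacement edges, and the inner vertices of the deleted connectors. Then $|J|=p(2\Lambda-1)-|F|+3(p'-1)\le h'/50$.

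Put the pieces in the middle of $p'$ of the missing paths. They will cover $|F|-3(p'-1)-h'$ vertices, which leaves $|J|+h'$ inner positions to be filled. At least $h'/2$ of these are in the other $p-p'$ paths. So we can put $J$ on vertices of degree two in those paths, leaving gaps of length at least two. Fill all gaps greedily from $Z$, finishing each with a connector. This uses exactly $h'$ vertices of $Z$. The template matches $I$ to $Y$ and the other $h$ vertices of $Z$, and the selectors cover these vertices accordingly.
\end{proof}

\section{Matchings of leaf edges}\label{sec:leaves}

\begin{proposition}\label{prop:leaves}
Let $\kappa\ll\delta_0$. If a rooted hypertree $T$ with $n-4$ vertices has at least $\delta_0n$ leaf edges whose parents are not $\kappa$-heavy, then $G$ contains $T$.
\end{proposition}

The first of two lemmas covers a prescribed set exactly, leaving a few slots unplaced.

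\begin{lemma}\label{lem:pool}
Let $q\ll1/r\ll\delta$. Let $S$ be a $q$-uniform set of slots, and let $X\subseteq V$ have size $2(|S|-r)$. Let $A,B$ be disjoint smooth sets with $|A\setminus X|,|B\setminus X|\le qn$ and $|X|/2-qn\le|A|,|B|\le|X|/2$. Suppose that
\begin{enumerate}[(a)]
\item each $x\in X$ is sent into each of $A\cap X$ and $B\cap X$ by at least $\delta|S|$ slots;
\item each colour of a slot in $S$ appears on at least $\delta n$ pairs between $A$ and $B$.
\end{enumerate}
Then all but $r$ slots of $S$ can be placed on disjoint pairs covering $X$.
\end{lemma}
\begin{proof}
Choose $1/r\ll1/b,\theta\ll\rho\ll1/s\ll\delta$, and put $g=bs$. Divide $X$ into halves $A'\supseteq A\cap X$ and $B'\supseteq B\cap X$.

A \emph{state} is a perfect matching $M$ between $A'$ and $B'$ whose edges are labelled by distinct slots. An edge is \emph{correct} if it has the colour of its label. The $r$ unused slots form the \emph{pool}. A set $Q$ of $g$ slots is \emph{balanced} if it is $\rho$-uniform and sends each $x\in X$ into each of $A',B'$ at least $\delta g/2$ times. A state is \emph{good} if its pool contains a balanced set and has no colour more than $s$ times. A random pool shows that a good state exists.

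Suppose that pool slots are placed on the non-$M$ edges of an $M$-alternating cycle. Switching along the cycle gives a new state in which all new edges are correct. It suffices to show that from a good state we can remove any given edge by such switches and return to a good state. Let $Q$ be the balanced set. All links below use slots of $Q$ that have not been used before.

\emph{Step 1.} Link the ends of the given edge through the rest of $M$, and switch.

\emph{Step 2.} Repeat the following $b$ times. Put $d=r/2s^2$. From the slots of the original pool that are outside $Q$ and not yet used, choose disjoint sets $D_1,\dots,D_s$, each of $d$ slots with distinct colours. Call an edge of $M$ \emph{forbidden} if the colour of its label occurs in the current pool. There are at most $2qr|S|\le\theta n$ such edges. A \emph{chain} is a sequence $b_0a_0,\dots,b_sa_s$ of distinct non-forbidden edges of $M$, with $a_i\in A'$, such that a slot of $D_i$ can be placed on $a_{i-1}b_i$.

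There is a family of $|M|-O(s\sqrt\theta n)$ chains whose $i$th edges are distinct for every $i$. Indeed, start with all non-forbidden edges, and extend the partial chains one step at a time along a matching given by Lemma~\ref{lem:near}. Before each step, delete the at most $sn$ pairs that would return a chain to one of its own edges. Each step loses $O(\sqrt\theta n)$ chains.

Choose a uniformly random chain of the family, link $a_s$ to $b_0$ avoiding the chain, and switch. Add the old labels of $b_1a_1,\dots,b_sa_s$ to a set $Q^*$. Each of these labels is uniform on all but an $O(s\sqrt\theta/\delta)$ proportion of $S$. So after $b$ repetitions $Q^*$ is w.h.p.\ balanced. It contains no colour more than $s$ times, because different chains contribute different colours.

\emph{Step 3.} If the pool contains colour $c$ exactly $m_c$ times, define its \emph{excess} to be $\sum_c\max(m_c-s,0)$. The excess is now at most $(b+1)\ell$. While it is positive, choose a pool slot $f\notin Q^*$ whose colour occurs more than $s$ times. Apply Lemma~\ref{lem:link}(i), with $\delta/2$, to the non-forbidden edges of $M$. By (b), $f$ can be placed on a pair $ab'$ such that the edges $ba$ and $b'a'$ of $M$ are both retained. If these edges are equal, relabel that edge with $f$. Otherwise link $a'$ to $b$ through the other retained edges, and switch. At most $\ell+1\le s$ slots enter the pool, all with new colours, so the excess decreases.

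The three steps use $O(b\ell^2)\le\delta g/1000$ slots of $Q$. Avoiding $s+1$ edges of $M$ costs each vertex at most $2(s+1)\rho g$ further slots. Hence Lemma~\ref{lem:link}(ii) always applies with $\delta/10$, and \eqref{eq:most2} holds. The final state is good.
\end{proof}

The second lemma absorbs the unplaced slots.

\begin{lemma}\label{lem:gadget}
Let $\rho\ll\varepsilon\ll\eta,1/r$, with $r$ even. Let $S$ be a $\rho$-uniform set of slots with $\eta n\le|S|\le n$. Suppose that at most a $(\log n)^{-10}$ proportion of $S$, and of $V$, is declared unusable. Then there are a set $S_0$ of usable slots, a set $Y$ of usable vertices with $|Y|=2(|S_0|+r)+4\le\varepsilon n$, and at most $\varepsilon^{-2}$ \emph{bad} colours, with the following property. Any $r$ further slots whose colours are not bad can be placed, together with $S_0$, on disjoint pairs in $Y$.
\end{lemma}
\begin{proof}
Let $L$ be the least integer with $\rho^{L-1}\le n^{-2}$. Then $L\to\infty$, $L\le\log n$ and $\varepsilon^{8L+8}\ge n^{-1/20}$. A \emph{word} is a sequence of $L$ slots, called its letters. The \emph{track} $[u,v]$ from a vertex $z$ is the walk obtained by applying $u_1,v_1,\dots,u_L,v_L$ in turn. If its vertices are distinct, then $u$ can cover all of them but the last, and $v$ can cover all of them but the first.

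We use the following fact. Consider a product of involutions given by independent uniform letters, of which $j$ occur exactly once. Then
\begin{equation}\label{eq:mix}
\text{the product maps a given $x$ to a given $y$ with probability $1/n\pm\rho^j$.}
\end{equation}
Indeed, condition on the other letters. The expected matrix is then $J/n$ plus a product of permutation matrices and $j$ copies of $\Phi(S)/|S|$.

\emph{Gadgets.} Take a complete binary tree with $N$ bottom nodes, where $\varepsilon^2n\le N<2\varepsilon^2n$, and give each bottom node one child, called a \emph{tip}. We use this tree in two ways. All letters and root vertices are uniform and independent.
\begin{itemize}
\item In a gadget of \emph{type I}, each node has a word and a vertex. The vertex of a child is the end of the track $[u,v]$ from the vertex of its parent. Here $v$ is the child's word and $u$ is the parent's word, shifted cyclically by one place if the child is a second child.
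\item In a gadget of \emph{type II}, each node has two vertices, its \emph{entry} and its \emph{exit}, and each node other than the root has two words $u,v$. The entry of a child is the end of $[u,v]$ from its parent's entry. Its exit is the end of $[v,u]$ from its parent's exit.
\end{itemize}
In type I, the vertex of a node is both its entry and its exit. The \emph{elements} of a node are its own letters and the vertices that it introduces.

Consider a subtree containing the root whose elements are all distinct. Then any one of its nodes can be \emph{freed}: we can place all slots of the subtree so as to cover all its vertices, except for the entry and exit of that node and, in type I, its word. To do so, leave the last vertex of the tracks uncovered along the path from the root to that node, and leave the first vertex uncovered on all other tracks.

A \emph{row} is a sequence of $2L+2$ gadgets, and a \emph{round} consists of two rows. We take $r/2+1$ rounds of independent gadgets. The first and last gadgets of a row have type I, except in the last round. All other gadgets have type II. There are at most $\varepsilon n$ elements in total.

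\emph{Coincidences.} Each vertex is uniform and independent of the letters. Vertices that descend from different root vertices are independent. Two vertices that descend from the same root vertex are joined by a path along tracks. We claim that this path has a letter occurring exactly once, and has at least $L-1$ such letters if it contains a whole track.

In type II no letter is repeated on the path. In type I, suppose first that the path contains a whole track, and take the deepest one. The path continues below it for $i<2L$ steps. These steps repeat $\lceil i/2\rceil$ of the $L$ new letters of that track, and contribute $\lfloor i/2\rfloor$ letters that occur once. If there is no whole track, the path lies in one track, where the claim is clear, or in two tracks that meet at a node. If it takes two steps into a child's track, the second step has an unrepeated letter. Otherwise it uses only $u_1$ or $u_2$ in the children's tracks, where $u$ is the word of the node. Then either it consists of $u_1$ and $u_2$, or $u_L$ occurs exactly once. This proves the claim.

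By \eqref{eq:mix}, a given element therefore coincides with some other element with probability $O(\varepsilon/\eta+L\rho)$.

Call the part of a gadget above its tips its \emph{skeleton}. A skeleton node is \emph{intact} if its elements and those of its ancestors are usable and occur only once in the skeletons. A tip \emph{survives} if its parent is intact and its own elements are usable and occur only once in all the gadgets.

A tip and its ancestors have $O(\log^2n)$ elements. By Markov's inequality, with probability at least $1/2$ a skeleton has the following property: given the skeleton, a random tip or one of its ancestors has an unusable element with probability at most $(\log n)^{-7}$. Condition each skeleton on this property. The skeletons remain independent, and the probability of an event involving at most two gadgets grows by a factor of at most four.

Given the skeletons, let $\mu_\Gamma$ be the law of the tip at a uniformly random bottom node of the gadget $\Gamma$. Write $\mu_\Gamma(y)$ for the probability that this tip has the element $y$. A possible tip is \emph{safe} if, given that it occurs, it fails to survive with probability at most $L^{-2}$. There are $O(rL)$ gadgets, and $n\sum_y\mu_\Gamma(y)\mu_{\Gamma'}(y)$ has expectation $O(L^2/\eta)$ for $\Gamma\ne\Gamma'$. By Markov's inequality we can fix the skeletons so that
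\begin{equation}\label{eq:skel}
\mu_\Gamma(\text{not safe})\le L^{-2},\qquad n\sum_y\mu_\Gamma(y)\mu_{\Gamma'}(y)\le1/\varepsilon\quad\text{for all }\Gamma\ne\Gamma'.
\end{equation}
The tips are still random and independent.

\emph{Solving a row.} An \emph{input} is a sequence of colours $c_1,\dots,c_{2L+1}$, which we regard as one colour followed by two words. A \emph{solution} is a sequence of tips $\sigma_0,\dots,\sigma_{2L+1}$, one from each gadget of the row, with $\operatorname{entry}(\sigma_i)=c_i*\operatorname{exit}(\sigma_{i-1})$. Write $\mu_i$ for the law of the $i$th gadget. The \emph{ideal solution} samples $\sigma_0$ from $\mu_0$, and then samples each $\sigma_i$ from $\mu_i$ conditioned on this equation.

By \eqref{eq:mix}, under $\mu_i$ the entry and the exit each take any given value with probability $(1\pm1/n)/n$. Hence each ideal $\sigma_i$ has law $(1+o(1))\mu_i$, and each possible solution has ideal probability $(1+o(1))n^{2L+1}\prod\mu_i(\sigma_i)$.

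Call an input \emph{fine} if the tips of the ideal solution have no common elements with probability at least $1/2$. By \eqref{eq:skel}, the probability that $\sigma_0$ meets $\sigma_1$, summed over all $c_1\in V$, is at most $2/\varepsilon$. Call $c_1$ \emph{bad} if this probability exceeds $1/10$ for some row. There are at most $\varepsilon^{-2}$ bad colours.

Now let the two words be uniform and independent. For $j\ge2$, given the earlier tips, the entry of $\sigma_j$ takes each value with probability at most $2\rho$. So for $i<j$, the tips $\sigma_i$ and $\sigma_j$ meet with probability at most $8\rho n\sum_y\mu_i(y)\mu_j(y)\le8\rho/\varepsilon$. Thus a colour that is not bad, followed by two random words, is fine with probability $1-o(1)$.

\emph{Solving a round.} Fix fine inputs for the two rows of a round. Unless it is the last round, also fix colours $c,c'$ that are not bad. We seek solutions of both rows that consist of surviving tips. Unless it is the last round, we also require two further conditions: $c$ followed by the words of the two first tips is fine for the first row of the next round, and $c'$ followed by the words of the two last tips is fine for its second row.

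Sample the two ideal solutions independently. The two words in each new input come from different rows, so they are independent and almost uniform. With \eqref{eq:skel}, this shows that with probability at least $1/4-o(1)$ all $4L+4$ tips are safe and disjoint, and both new inputs are fine. Such a configuration occurs among the actual tips with probability $\prod N\mu_\Gamma(\sigma_\Gamma)$. Given that it occurs, all its tips survive with probability at least $1-(4L+4)/L^2$. So the expected number of pairs of solutions of the required kind is at least
\[
\tfrac15n^2(N/n)^{4L+4}\ge n^{1.9}.
\]

Surviving tips are disjoint. Hence resampling one tip changes the set of survivors by $O(L)$ tips, and each survivor lies in at most one solution of its row. Our count therefore changes by $O(Ln)$. There are at most $n$ tips, so the count is zero with probability at most $\exp(-n^{0.7})$. There are only $n^{O(L)}$ choices of round, inputs and $c,c'$. So we can fix the tips so that the required solutions always exist.

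\emph{Conclusion.} Let $Y$ and $S_0$ consist of the vertices and slots of the intact nodes and surviving tips. Add to $S_0$ another $4L+2$ distinct usable slots that form fine inputs for the first round; a random choice works. Given $r$ further slots, use two of them as $c,c'$ for each later round, and solve the rounds in order. Free the chosen tip in each gadget, and place the input slots between consecutive tips. Each word released by a gadget of type I is placed in the next round. So all slots are placed, and the only uncovered vertices of $Y$ are the four ends of the last two rows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:leaves}]
Choose $q\ll1/r\ll\delta\ll\delta_0$, with $r$ even. By dyadic pigeonholing, there are $d_0\le\kappa n$ and a set $Z$ of $\lceil\delta n/d_0\rceil\ge\delta/\kappa$ vertices, each the parent of at least $d_0$ leaf edges. Let $S$ consist of $d_0$ such edges at each vertex of $Z$, and let $T^-=T-S$.

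Choose $\eta\ll q$ so that either $|Z|\le\eta n$ (the \emph{small case}) or $\eta\ll|Z|/n$ (the \emph{large case}). One of two fixed values of $\eta$ will do. Then choose $\kappa\ll1/w\ll\varepsilon\ll\eta$. Let $Z_1\subseteq Z$ have size $\min(|Z|,\eta n)$. Split $T^-$, take a core $K\supseteq Z_0\cup Z_1$ with $|K|=O(|Z_1|)$, embed it, and construct $M_0$.

Put $\beta=|S|/n-5q$, so that $\beta=(1+o(1))\delta$. Independently assign each class to $A$, $B$, $W$ or the stars, with probabilities $\beta,\beta,q,2a/n$, and to $R$ otherwise. Give each star pair of colour $u$ a random order and a random type $j\in\{0,1,2\}$. The probability of type $j$ is the proportion of star edges at $u$ that have $j$ children in $Z$. W.h.p.\ $A,B,R$ are smooth, $|R|\ge2m+qn$, and $W$ has the connectors required in Lemma~\ref{lem:greedy}. Also, each colour that is not a hub appears on at least $\delta^3n$ pairs between $A$ and $B$.

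Apply Lemma~\ref{lem:gadget} to the edges of $S$ with parent $z\in Z_1$, giving them the colours $\psi(z)$. W.h.p.\ these slots are $\kappa^{1/3}$-uniform. Declare unusable the vertices of $\varphi(K)\cup A\cup B$ and the slots with $\psi(z)\ne\varphi(z)$. We obtain $Y$, $S_0$ and the bad colours. From now on regard $Y$ as occupied.

By \eqref{eq:M0}, all but $O(\eta n)$ star edges can be embedded on unoccupied star pairs of their own colour and type, with children from $Z$ first. Complete the embedding of $T^-$ by Lemma~\ref{lem:greedy}. At most $\eta n$ slots of $S\setminus S_0$ have a colour that is bad or is a hub; place these greedily in $W$. Let $S'$ be the rest of $S\setminus S_0$, and let $X$ be the set of unoccupied vertices. As $T$ has $n-4$ vertices, $|X|=2(|S'|-r)$. Also $|S\setminus S'|=O(\eta n)$ and $X\supseteq(A\cup B)\setminus\varphi(K)$.

We claim that we can arrange the following: $\varphi(Z)$ is $q$-uniform, and each $x\notin\varphi(K)$ is sent into each of $A\setminus\varphi(K)$ and $B\setminus\varphi(K)$ by at least $\delta|Z|/3$ colours of $\varphi(Z)$.

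In the small case, $Z\subseteq K$, so $\varphi(Z)$ is w.h.p.\ $O(\eta)$-uniform. Fix $x$. As long as $x$ is unoccupied, each step in the embedding of the core completes at most two pairs of colour $x$, and completes any with probability $O(\eta)$. So w.h.p., if $x\notin\varphi(K)$, then $\varphi(z)*x\notin\varphi(K)$ for at least half of the $z\in Z$. The random choice of $A$ and $B$ now gives the claim.

In the large case, let $\Psi(c)$ be the block diagonal matrix with the block $\Phi(c)$ and the scalar blocks $1_A(c*x)-\beta$ and $1_B(c*x)-\beta$ for $x\notin\varphi(K)$. For such $x$, the vertices $c$ and $c*x$ lie in different classes unless $c=x$. So w.h.p.\ $\|\Psi(R)\|\le n^{2/3}$. By the same observation and \eqref{eq:M0}, the set $Z^*$ of vertices of star pairs that are intended for children in $Z$ satisfies $\|\Psi(Z^*)\|=O(n/w)$. The second part of Lemma~\ref{lem:greedy} then gives $\|\Psi(\varphi(Z))\|\le2\eta^{1/3}n\le q|Z|$. Since $|K|=O(\eta n)$, the claim follows.

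Thus Lemma~\ref{lem:pool} applies to $S'$ and $X$, with $6q$ and $\delta^3$ in place of $q$ and $\delta$. The $r$ slots that it leaves are placed in $Y$, together with $S_0$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:all} and~\ref{thm:four}}\label{sec:final}

The last two sections combine to give a stronger form of Theorem~\ref{thm:four}.

\begin{theorem}\label{thm:dense}
Let $\kappa\ll\delta$, and let $T$ be a rooted hypertree with at most $n-4$ vertices. If at least $\delta n$ edges of $T$ are not leaf edges with a $\kappa$-heavy parent, then $G$ contains $T$.
\end{theorem}
\begin{proof}
Attaching a path at a child of a leaf edge preserves the hypothesis, so assume that $T$ has $n-4$ vertices. Choose $\kappa\ll\delta'\ll1/\Lambda\ll\delta$. By Proposition~\ref{prop:leaves}, we may assume that fewer than $\delta'n$ leaf edges have a parent that is not $\kappa$-heavy.

Delete the leaf edges with $\kappa$-heavy parents. The remaining hypertree has at least $\delta n$ edges and at most $\delta'n+1/\kappa$ leaf edges. So all but $3\delta'n$ of its edges have exactly one edge directly below them and no $\kappa$-heavy child. These edges form at most $3\delta'n$ bare paths of $T$, which contain $\delta n/2\Lambda$ edge-disjoint bare paths of length $\Lambda$. Add two edges at an end of one of them and apply Proposition~\ref{prop:paths}.
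\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Extend the hypertree to $n-4$ vertices by attaching a path at a vertex of degree one. Apply Theorem~\ref{thm:dense} with $\delta=1/\log n$. If $C$ is large, no vertex is $\kappa$-heavy.
\end{proof}

It remains to treat hypertrees that consist almost entirely of a few stars.

\begin{proposition}\label{prop:sparse}
Let $1/t\ll\kappa_1\ll\delta_1\ll\kappa_0\ll\delta_0\ll1/\log n$, and let $T$ be a rooted hypertree with $(n-1)/2-t$ edges. Suppose that, for both $i=0$ and $i=1$, fewer than $\delta_in$ edges of $T$ are not leaf edges with a $\kappa_i$-heavy parent. Then $G$ contains $T$.
\end{proposition}
\begin{proof}
Choose $1/t\ll1/w\ll\kappa_1$ and $\delta_0\ll\rho\ll1/s\ll1/\log n$. Split $T$, with $H_0$ consisting of the root and the $\kappa_1$-heavy vertices, and embed the core. In this proof, $m\le\delta_1n$ is the number of edges in batches, and $a_u$ is the number of non-special leaf edges at the hub $u$. Call a hub \emph{big} if it is $\kappa_0$-heavy. We use Lemma~\ref{lem:round} with $k=w^3$, and write $E=k^{14}$.

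\emph{The stars.} Put $N=(n-1)/2-|K|$, $b_u=a_u+4E$ and $m'=N-\sum b_u$. Then $m+t/2\le m'\le2\delta_1n$. Put $\alpha=m'/N$. For each hub $u$, take a matching $N_u$ of $N$ pairs of colour $u$ that avoids $\varphi(K)$. Round these, with weights $b_u/(N-m')$, to a matching $M$ that has $b_u/(1-\alpha)\pm E$ edges of colour $u$.

For each big $u$, round $M$ and $N_u$, with weights $1-\alpha$ and $\alpha$, to a matching $M_u$. Here the type of an edge records both its colour and its matching. Then $|M\setminus M_u|\le3\delta_1n$, and
\begin{equation}\label{eq:Mu}
M_u\text{ has at least }b_v-3E+m'1_{u=v}\text{ edges of colour $v$, for each hub }v.
\end{equation}
Let $M^*$ consist of the edges of $M$ that have a big colour and lie in every $M_u$. As $\delta_1\ll\kappa_0$, it covers all but $O(\delta_0n)$ vertices.

We shall embed the bridges and batches so that all new vertices lie in $V(M^*)$ and at most $m'$ edges of $M^*$ are touched. This suffices. Indeed, if $e_v$ edges of colour $v$ are touched, choose weights $\lambda_u\ge e_u/m'$ of sum one on the big hubs. Delete the touched edges from each $M_u$. The resulting matchings avoid all embedded vertices. By \eqref{eq:Mu}, their weighted average has at least $b_v-3E$ edges of each colour $v$. Rounding once more gives a matching with at least $a_v$ edges of each colour $v$, which completes the embedding.

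\emph{Catalysts.} Call a batch \emph{good} if it is regular and has no special edge. Call its $w$ edges with parent outside $H$ \emph{light}. Mark each light edge independently with probability $1/2$. A marked edge is a \emph{catalyst} if its parent is not a child of a marked edge. We can fix the marks so that each good batch $Q_j$ has a set $C_j$ of at least $w/5$ catalysts.

Embed a good batch $Q_j$ in two phases. First embed $Q_j\setminus C_j$, using slots of $C_j$ for links. Now all parents of $C_{j+1}$ are embedded. Then embed what is left of $C_j$, using slots of $C_{j+1}$ for links.

Bridges, edges of batches that are not good, and leftover catalysts that are not followed by a good batch are embedded individually. For each of these we choose a uniformly random connector or edge whose new vertices lie in untouched edges of $M^*$. There are $O(w^3)$ such steps.

\emph{A step of a phase.} Suppose that the current set $C$ of catalysts is $\rho$-uniform. Orient the untouched edges of $M^*$ arbitrarily, and apply Lemma~\ref{lem:link}(i) with $\delta=1/\log n$. The retained edges cover all but $\theta n$ vertices, where $\theta=\rho^{3/2}$. There are two kinds of steps.

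(1) To embed $j\le s$ edges with the same hub $u$ as parent, extend the retained edges to a perfect matching $\tau$ of $V\setminus\{u\}$. Together with the pairs of colour $u$, it forms alternating cycles, possibly of length two. Arrange the pairs of colour $u$ in a circular list by going around these cycles one after another. Take $j$ consecutive pairs from a uniformly random position, each in random order, conditioned on all their vertices lying in retained edges. With the $\tau$-edges that they meet, these pairs form whole cycles and at most two paths.

(2) To embed light edges, extend the retained edges to an involution $\tau$ of $V$. For parents at $c_1,\dots,c_j$ and a uniformly random $x_0$, put $y_i=c_i*x_{i-1}$ and $x_i=\tau(y_i)$. Embed the $i$th edge on $x_{i-1}y_i$, conditioned on $x_0,\dots,x_j$ lying in distinct retained edges. With these retained edges, the new pairs form one path.

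If at least $d=\rho^{-3}$ light edges remain in the phase, we take $j=s$. For a random sequence of $s$ of them, some $y_i$ returns to an earlier $\tau$-edge with probability $O(s^2/d)$. So we can fix a sequence for which this has probability at most $\theta$. If fewer than $d$ remain, we take $j=1$. Then no return is possible, since retained edges have big colours and $c_1$ is not a hub.

In both cases, close each path into an alternating cycle by a link through the other retained edges, using unused slots of $C$. Each set of catalysts serves in two phases, in which $O(\ell(w/s+d))$ of its slots are used. Avoiding the $O(s)$ edges touched in the current step costs each vertex $O(s\rho|C|)$ further slots. So Lemma~\ref{lem:link}(ii) applies with $1/(4\log n)$, and \eqref{eq:most2} holds. On an alternating cycle, the number of touched edges of $M^*$ equals the number of embedded edges of $T$. Hence at most $m+O(w^3)\le m'$ edges are touched altogether.

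\emph{Uniformity.} Apart from its links, each step embeds a set of at most $2s$ vertices that is determined before the step. Each of these vertices is uniform on $V$ or on $V\setminus\{u\}$ before we condition, and we condition on an event of probability $1-O(s\theta)$. So, given the past, its position $x$ satisfies $\|\mathbb E\Phi(x)\|\le\rho/2$. The same holds for the core and for the individual steps.

The parent of a catalyst is never embedded by a link. Therefore the matrix Azuma inequality, applied to the at most $w$ steps that embed parents of $C_j$, gives
\[
\|\Phi(C_j)\|\le\rho|C_j|/2+O(s\sqrt w\log n)\le\rho|C_j|
\]
w.h.p., provided that the process has not stopped earlier. A union bound over the batches shows that w.h.p.\ it never stops.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Choose parameters as in Proposition~\ref{prop:sparse}, so that Theorem~\ref{thm:dense} also holds for $(\kappa_0,\delta_0)$ and for $(\kappa_1,\delta_1)$. Choose $C$ with $(\log n)^C\ge2t$. Extend the hypertree to $(n-1)/2-t$ edges and root it. Then either Theorem~\ref{thm:dense} or Proposition~\ref{prop:sparse} applies.
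\end{proof}

\medskip
\noindent\textbf{Concluding remarks.}
We have not optimized $C$. The main open question is whether every hypertree with $n-O(1)$ vertices, or even $n-4$ vertices, can be embedded. This is the analogue of a conjecture of Montgomery, Pokrovskiy and Sudakov on rainbow trees~\cite{MPS}. By Theorem~\ref{thm:dense}, the only remaining hypertrees are those in which polylogarithmically many stars contain all but an $o(1)$ proportion of the edges. For these, the problem is closely related to the multiplicity version of the Ryser--Brualdi--Stein conjecture~\cite{AFMS}. In the rainbow setting, very large stars are known to create extra obstructions~\cite{MP}.

\appendix
\section{Hypertree splitting}\label{sec:split}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
We use the heavy path decomposition of~\cite{ST}. For each non-leaf edge, choose as its \emph{heir} an edge directly below it with the most descendants. Edges that are not heirs are \emph{heads}. A head and its successive heirs form a \emph{thread}. The \emph{level} of an edge is the number of heads on the path from the root to it, inclusive. There are at most $\log n+1$ levels. Heads with the same parent have the same level, and each vertex is the parent of at most one heir.

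At each level, start with the heads whose parents are not in $H_0$. While some vertex is the parent of more than a $1/2w$ proportion of the remaining heads, add it to $H$ and discard its heads. This adds $O(w\log n)$ hubs per level.

To \emph{deal} a list of $m$ edges, put $p=\lfloor m/w\rfloor$. For $j=1,\dots,p$, form a batch from the positions $j,j+p,\dots,j+(w-1)p$. Then put the remaining edges, in order, into batches of size one. We treat the levels in order, and each level in three stages.
\begin{enumerate}[(a)]
\item Deal the heads with parent outside $H$, listed so that equal parents are consecutive. Each parent occurs at most $m/2w\le p$ times, so the parents within a batch are distinct.
\item List the non-leaf heads with parent in $H$ so that equal parents are consecutive, and cut the list into groups of $w$. The $j$th batch consists of the $j$th group and the heirs of the $(j-1)$st group.
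\item Deal the remaining heirs, listed thread by thread from the top. Add the parents of the first batch to $Z_0$.
\end{enumerate}
Finally, add $H$ to $Z_0$, and remove from the batches all leaf edges with parent in $H$. Properties (i) and (ii) follow from the construction. Apart from $O(w)$ batches per level, an irregular batch contained an heir with parent in $H$, or contains a group with two different parents. There are at most $2|H|$ such batches, which gives (iii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
Work in the rooted incidence tree, whose nodes are the vertices and edges of $T$. Close $Z$ under lowest common ancestors, which gives at most $2|Z|$ nodes. For each edge in this set, add its three vertices. Then, for each other edge with two vertices in the set, add that edge and its third vertex. The two vertices are the parent and a child, and no member of the set lies below the third, so no new such edge arises. Both operations preserve closure. The vertices in the resulting set form $K$, and $|K|\le12|Z|$.

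Let $z\in K$ be a child of $e\not\subseteq K$, and let $e'$ be the edge above $e$. None of $e$, its parent and $e'$ is in the closed set. Hence every member of the set below $e'$ is $z$ or lies below $z$. So the other three children in the bridge are outside $K$. Moreover, each of $e$ and $e'$ determines $z$, so the bridges are edge-disjoint.
\end{proof}

\end{document}
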